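# Provable Robust Learning of Polynomial Threshold Functions: Angular Flows and Gaussian Splitting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of learning a classifier $\operatorname{sign}(p(x))$ from adversarially corrupted data, where $x\in\mathbb R^d$ is Gaussian and $p$ is a polynomial of constant degree. Beyond degree one, known algorithms either lose a power of the noise level in their error or take time $d^{\mathrm{poly}(1/\epsilon)}$. For every degree and every $\mu>0$, we give an algorithm with error
$$(1+\mu)\,\mathrm{OPT}+(2+\mu)\,\eta+\epsilon ,$$
where $\mathrm{OPT}$ is the best error in the class and $\eta$ is the fraction of examples replaced by the adversary. It runs in time $d^{C}\,2^{\mathrm{poly}(1/\epsilon)}$, with $C$ independent of $\epsilon$, $\eta$ and $\mathrm{OPT}$. The same guarantee holds for any Boolean function of a constant number of polynomial threshold functions. The proof extends the interpolation behind angular calibration from linear to polynomial scores. We realize that interpolation by a nonlinear flow which preserves the Gaussian measure exactly and the degree of every low-degree polynomial approximately.

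## 1 Introduction

Polynomial threshold functions (PTFs) are among the most basic nonlinear classifiers. They include halfspaces, quadratic discriminants and polynomial kernel machines. On clean data they can be learned by linear programming. On corrupted data the problem is much harder, even with Gaussian features, and the central question is how much accuracy an efficient algorithm must give up.

For halfspaces the answer is well understood. Localization gives error proportional to the noise level in polynomial time [1, 14]. Daniely [6] obtained the ratio $1+\mu$ for homogeneous halfspaces and asked for extensions to richer classes. Recent work provides such extensions for multi-index models, which depend on a few linear projections of $x$. Diakonikolas, Iakovidis, Kane and Zarifis [9] gave a constant-factor learner for multiclass linear classifiers in time $\mathrm{poly}(d)\,2^{\mathrm{poly}(1/\epsilon)}$. The ratio $1+\mu$, with an exponent of $d$ that does not depend on $\epsilon$, is now known for Boolean functions of $k$ halfspaces [11, 8].

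A PTF of degree $m\ge2$ need not depend on a few projections, and here two kinds of guarantee are known. Polynomial regression has error $\mathrm{OPT}+\epsilon$ but takes time $d^{\widetilde O(m^2/\epsilon^2)}$ [17, 24]. Its counterparts for corrupted features also have an exponent that grows with $1/\epsilon$ [21]. Algorithms with a fixed exponent lose a power of the noise level $\eta$. Their error was roughly $\eta^{1/(m+1)}$ in [14], and Diakonikolas, Kane, Kontonis, Liu and Zarifis [10] improved it to $O_{c,m}(\eta^{1-c})$ for any constant $c>0$. For combinations of PTFs, the recent paper [12] treats intersections in degree two.

To our knowledge, it has remained open whether PTFs admit any constant-factor approximation in time that is a fixed polynomial in $d$. We settle this question. Our contributions are as follows: (i) we construct a measure-preserving flow that interpolates between a polynomial score and independent Gaussian noise; (ii) we show that the value of any low-degree polynomial can be revealed in a way that leaves a Gaussian learning problem of the same degree; (iii) we deduce a learner with ratio $1+\mu$ under label noise, and error linear in $\eta$ under arbitrary corruption, for every Boolean function of $k$ PTFs of degree $m$. The dependence of our running time on $1/\epsilon$ is exponential, as in [9], whereas it is polynomial in [10]. We do not resolve whether this can be avoided.

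Our starting point is the angular calibration of Li and Sur [22]. Given a fitted linear score, they write the true logit as a trigonometric combination of that score and a fresh Gaussian variable, and they predict by the resulting conditional mean. We carry this decomposition over to nonlinear scores.

Several other ingredients are borrowed. Our notion of regularity is that of De and Servedio [7], and related decompositions of polynomials appear in [19, 10]. Our vector field has the form of a generalized Nosé–Hoover thermostat [3], and flows on Gaussian space go back to [5]. Partitioning space until sandwiching polynomials apply in each cell is used for multi-index models in [8]. Our splitting test resembles one-sided polynomial regression [18], and our measure of progress adapts the square-root criterion of Kearns and Mansour [20].

## 2 Setting

Let $d\ge2$ and $\gamma=N(0,I_d)$, and write $\|\cdot\|$ for the norm of $L^2(\gamma)$. Let $\mathcal P_D$ denote the polynomials of degree at most $D$, and set $\operatorname{sign}(0)=1$. The class $\mathcal C_{k,m}$ consists of the functions
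$$f(x)=g\big(\operatorname{sign}p_1(x),\dots,\operatorname{sign}p_k(x)\big),\qquad p_1,\dots,p_k\in\mathcal P_m,\quad g:\{\pm1\}^k\to\{0,1\}.$$

Let $\mathcal D$ be any distribution on $\mathbb R^d\times\{0,1\}$ with $x$-marginal $\gamma$, and put
$$\operatorname{err}(h)=\mathbb P_{\mathcal D}(h(x)\ne y),\qquad \mathrm{OPT}=\inf_{f\in\mathcal C_{k,m}}\operatorname{err}(f).$$
An *$\eta$-corrupted sample* is obtained by drawing $n$ examples from $\mathcal D$, after which an adversary inspects them and replaces at most $\eta n$ by arbitrary pairs $(x,y)$ [2]. The case $\eta=0$ is agnostic learning.

We count arithmetic operations on real numbers and random draws at unit cost. Singular value decompositions, matrix exponentials and one-dimensional Gaussian integrals and quantiles are treated as exact, at polynomial cost. Unless stated otherwise, constants $c,C$ and the polynomials written $\mathrm{poly}(\cdot)$ depend only on a working degree $D$. In particular, they do not depend on $d$.

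Let $\mathcal H_\ell$ be the span of the Hermite polynomials of degree exactly $\ell$, and let $[p]_\ell$ be the projection of $p$ onto it. Then
$$\|\nabla p\|^2:=\mathbb E|\nabla p|^2=\sum_\ell \ell\,\|[p]_\ell\|^2 .$$
Each element of $\mathcal H_\ell$ is $I_\ell(A)$ for a unique symmetric $\ell$-tensor $A$, and $\|I_\ell(A)\|^2=\ell!\,\|A\|_F^2$. We write $A^{(r)}$ for $A$ viewed as a $d^r\times d^{\ell-r}$ matrix.

## 3 Introducing angular flows

Take a unit vector $u$ and an independent $t\sim N(0,1)$. Rotating the pair $(u^\top x,t)$ by an angle $\theta$, and leaving the rest of $x$ unchanged, gives a standard Gaussian pair $(x',t')$ with
$$u^\top x=\sin\theta\cdot t'+\cos\theta\cdot u^\top x'. \tag{1}$$
Once $t'$ is revealed, the logit is a known number plus fresh Gaussian noise. Up to taking the complementary angle, this is the decomposition in [22]. Moreover, every polynomial in $x$ becomes a polynomial in $x'$ of no larger degree.

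Linear scores are not enough for our purpose. A bounded number of fixed linear projections tells us almost nothing about $(x_1x_2+x_3x_4+\cdots)/\sqrt d$. We therefore ask:

> *What replaces the rotation (1) when the score is a polynomial?*

**Definition 3.1 (Regular score).** A *score of degree $j\ge1$* is a polynomial $z=I_j(A)/\sqrt{j!}$ with $\|A\|_F=1$. It is *$\tau$-regular* if $\|A^{(r)}\|_{\mathrm{op}}\le\tau$ for all $1\le r<j$. Its *lowering operator* is the linear map $a$ given by $ap=[zp]_{\ell-j}$ for $p\in\mathcal H_\ell$, with $ap=0$ if $\ell<j$.

Linear scores are $0$-regular, and for $z=u^\top x$ the operator $a$ is differentiation along $u$. In general $\|ap\|$ measures how strongly $p$ depends on $z$.

**Definition 3.2 (Angular step).** The *angular flow* $\Phi_s$ of a score $z$ of degree $j$ is the flow on $\mathbb R^{d+1}$ of the vector field
$$X(x,t)=\Big(\frac tj\,\nabla z(x),\;-z(x)\Big).$$
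Fix an angle $\theta$ and $\sigma\in(0,1/2)$. On input $x$, the *angular step* draws $t\sim N(0,1)$ and $\zeta\sim N(0,I_{d+1})$, and sets
$$(x',t')=\sqrt{1-\sigma^2}\;\Phi_{-\theta}(x,t)+\sigma\zeta .$$
It divides $\mathbb R$ into $M=\lceil\sigma^{-2}\rceil$ intervals of equal Gaussian mass and returns $(i,x')$, where interval $i$ contains $t'$.

For a linear score the flow is the rotation (1). The next theorem shows that the useful properties of this rotation persist for regular scores. The proof is in Appendix A.

**Theorem 3.3.** *For each $D$ there is an angle $\theta\in(0,1]$ such that the following holds for every $\tau$-regular score of degree at most $D$, when $x\sim\gamma$.*

*(a) The index $i$ is uniform, and $x'\sim\gamma$ is independent of $i$.*

*(b) For every $p\in\mathcal P_D$ there are polynomials $p^{1},\dots,p^{M}$ of degree at most $\deg p$, computable in time $Md^{O(D)}$, such that*
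$$\mathbb E\,|p(x)-p^i(x')|\le C(\tau+\sigma)\|\nabla p\|, \tag{2}$$
$$\frac1M\sum_{i}\|\nabla p^i\|^2\le\|\nabla p\|^2-c\,\|ap\|^2. \tag{3}$$

*(c) For $\beta\in(0,1)$, the step can be simulated from $(x,t,\zeta)$ with $d^{O(D)}\sigma^{-2}2^{\mathrm{poly}(1/\beta)}$ arithmetic operations and comparisons. The total variation error, averaged over $x\sim\gamma$, is at most $\beta$.*

The intuition is as follows. Along the flow, $\dot t=-z$ and $\dot z=t\,|\nabla z|^2/j$. For a regular score, $|\nabla z|^2/j$ concentrates near one, so the pair $(z,t)$ nearly rotates. Thus

> *A regular score can be exchanged for Gaussian noise as if it were a coordinate.*

## 4 Main Result I: Revealing a polynomial leaves a Gaussian problem

Conditioning $\gamma$ on the value of a polynomial can produce a measure that is far from Gaussian. This is the main obstacle to localization for PTFs. The next theorem removes it by revealing some additional information and changing variables. It is proved in Appendix B by composing angular steps, whose scores are supplied by Section 6.

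**Theorem 4.1 (Gaussian splitting).** *Given $q\in\mathcal P_D$ and $\delta\in(0,1/2)$, one can construct in time $d^{O(D)}2^{\mathrm{poly}(1/\delta)}$ a set $\mathcal J$ of size $2^{\mathrm{poly}(1/\delta)}$, numbers $(c_J)_{J\in\mathcal J}$, and a randomized map $x\mapsto(J,x')\in\mathcal J\times\mathbb R^d$ with the following properties when $x\sim\gamma$.*

*(a) The law of $(J,x')$ is within total variation distance $\delta$ of $\mathrm{Unif}(\mathcal J)\otimes\gamma$.*

*(b) $\mathbb P\big(|q(x)-c_J|>\delta\|q\|\big)\le\delta$.*

*(c) For every $p\in\mathcal P_D$ there are polynomials $(p^J)_{J\in\mathcal J}$ of degree at most $\deg p$ such that*
$$\mathbb P\big(\operatorname{sign}p(x)\ne\operatorname{sign}p^J(x')\big)\le\delta .$$

*The map is evaluated from $x$ and an independent random seed by $d^{O(D)}2^{\mathrm{poly}(1/\delta)}$ arithmetic operations and comparisons.*

Part (c) holds for polynomials $p$ that the construction never sees, so it applies to an unknown target. Because the degree does not increase, the theorem can be applied again inside each cell $J$.

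## 5 Main Result II: Polynomial threshold functions admit an approximation scheme

We now state the learning guarantee. Its proof is in Appendix C.

**Theorem 5.1.** *Fix $k,m\ge1$ and $\mu\in(0,1]$. There are constants $C_1,C_2$, depending only on $k,m,\mu$, and an algorithm with the following guarantee. Given $\epsilon\in(0,1/2)$ and an $\eta$-corrupted sample of size $n=\lceil d^{C_1}2^{(1/\epsilon)^{C_2}}\rceil$, it runs in time $n^{O(1)}$ and returns a classifier $h$ such that, with probability at least $0.9$,*
$$\operatorname{err}(h)\le(1+\mu)\,\mathrm{OPT}+(2+\mu)\,\eta+\epsilon .$$
*The algorithm does not need to know $\mathrm{OPT}$ or $\eta$. For fixed $k$ and $m$, the exponent $C_1$ is polynomial in $1/\mu$.*

In particular, the running time is polynomial in $d$ whenever $\epsilon\ge(\log d)^{-1/C_2}$. The growth of $C_1$ with $1/\mu$ is to be expected. Statistical query algorithms need complexity $d^{\Omega(1/\epsilon^2)}$ to reach $\mathrm{OPT}+\epsilon$ even for halfspaces [13], and one may take $\mu=\epsilon$; see also [8].

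The algorithm grows a tree. At each node it looks for a polynomial of constant degree that distinguishes the examples of one label from a Gaussian sample. If it finds one, it applies Theorem 4.1 and continues in each cell. If it finds none, every member of $\mathcal C_{k,m}$ has almost the same distribution under both labels. Predicting the more frequent label is then optimal up to a factor $1+\mu$, however rare the other label is. This comparison needs accuracy of order $\mu$ rather than $\epsilon$, which is why the exponent of $d$ does not depend on $\epsilon$.

## 6 Finding a regular score

By (3), an angular step makes progress on a polynomial $q$ when $\|aq\|$ is not too small. By (2), its error is governed by the regularity of the score. The following proposition provides a score whose error can be made far smaller than its progress. The proof is in Appendix D.

**Proposition 6.1.** *Let $0<\lambda_0\le\lambda_1\le\dots\le\lambda_D\le1$, and let $q\in\mathcal P_D$ be nonconstant. In time $d^{O(D)}$ one can find $j\in\{1,\dots,D\}$ and a $(\lambda_{j-1}/\lambda_j)$-regular score of degree $j$ whose lowering operator satisfies*
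$$\|aq\|\ge c\,\lambda_j\|\nabla q\| .$$

## 7 Extensions and future directions

The Gaussian assumption can be relaxed. Suppose the $x$-marginal of $\mathcal D$ has a density $\psi$ with respect to $\gamma$, and $\|\psi\|^2\le\Lambda$. The proof of Theorem 5.1 uses the marginal only to bound the probability of the event $\mathcal B_f$ in Proposition C.3. By Cauchy–Schwarz this probability is at most $\sqrt{2\Lambda\epsilon}$. Rescaling $\epsilon$ therefore gives the same theorem in time $d^{O(C_1)}2^{\mathrm{poly}(\Lambda/\epsilon)}$, without knowledge of $\psi$.

The main question we leave open is whether the running time can also be made polynomial in $1/\epsilon$. Our tree has depth only $O(\log(1/\epsilon))$, and the exponential cost comes from the number of cells in Theorem 4.1. We also do not know whether the guarantee can be attained by a hypothesis that is itself a PTF.

## A Proof of Theorem 3.3

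We first recall the product formula and derive a consequence for regular scores.

**Proposition A.1 ([23, Chapter 2]).** *For symmetric tensors $A,B$ of orders $j,\ell$,*
$$I_j(A)I_\ell(B)=\sum_{r=0}^{\min(j,\ell)}r!\binom jr\binom\ell r\, I_{j+\ell-2r}\big(\operatorname{sym}(A\otimes_rB)\big),$$
*where $\otimes_r$ contracts $r$ indices.*

Define $a^*p=[zp]_{\ell+j}$ for $p\in\mathcal H_\ell$. Multiplication by $z$ is symmetric, so $a^*$ is the adjoint of $a$. By Proposition A.1, both have norm at most $C$ on $\mathcal P_D$. We also use the operator $L=\Delta-x\cdot\nabla$, which equals $-\ell$ on $\mathcal H_\ell$.

**Lemma A.2.** *If $z$ is a $\tau$-regular score of degree $j\le D$ and $p\in\mathcal P_D$, then*
$$\|zp-ap-a^*p\|\le C\tau\|p\|,\qquad \|j^{-1}\nabla z\cdot\nabla p-ap\|\le C\tau\|p\| .$$

*Proof.* It suffices to treat $p=I_\ell(B)$. Write $zp=\sum_rT_r$ with $T_r\in\mathcal H_{j+\ell-2r}$, so that $T_0=a^*p$ and $T_j=ap$. For $1\le r<j$ we have $\|A\otimes_rB\|_F\le\|A^{(r)}\|_{\mathrm{op}}\|B\|_F$, and hence $\|T_r\|\le C\tau\|p\|$. This gives the first bound. The second follows from
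$$2\nabla z\cdot\nabla p=L(zp)-zLp-pLz=\sum_r2r\,T_r .\qquad\square$$

*Proof of Theorem 3.3.* Here norms and expectations on $\mathbb R^{d+1}$ refer to its standard Gaussian measure.

**Step 1: the flow preserves the Gaussian measure.** We have
$$\operatorname{div}X-(x,t)\cdot X=\frac tj\,Lz+tz=0 .$$
By Liouville's theorem, $\Phi_s$ carries the Gaussian measure on its domain to the Gaussian measure on its image. Also $\mathbb E|X|^2=1/j+1\le2$. The expected length of a trajectory, over those times in $[-1,1]$ at which it exists, is therefore at most $2\sqrt2$.

A trajectory of finite length stays in a compact set and cannot explode. So for $|s|\le1$ the map $\Phi_s$ is defined almost everywhere and preserves the Gaussian measure. It follows that $(x',t')$ is standard Gaussian, which proves (a).

**Step 2: a polynomial model of the flow.** Let $h_r$ be the orthonormal Hermite polynomials in $t$. They satisfy $\partial_th_r=\sqrt r\,h_{r-1}$ and $(t-\partial_t)h_r=\sqrt{r+1}\,h_{r+1}$. Define the orthogonal sums
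$$\mathcal W_\ell=\bigoplus_{r:\,jr\le\ell}h_r(t)\,\mathcal H_{\ell-jr},\qquad \mathcal W=\bigoplus_{\ell\le D}\mathcal W_\ell,$$
and the operator
$$G=(t-\partial_t)\,a-a^*\partial_t .$$
This operator maps each $\mathcal W_\ell$ into itself, is skew-adjoint, and has norm at most $C$ on $\mathcal W$. Thus $V_s=e^{sG}$ is an isometry of each $\mathcal W_\ell$.

For $F\in\mathcal W$,
$$(X\cdot\nabla-G)F=t\,\big(j^{-1}\nabla z\cdot\nabla_x-a\big)F-(z-a-a^*)\,\partial_tF .$$
Applying Lemma A.2 to the coefficient of each $h_r$ shows that this has norm at most $C\tau\|F\|$. Differentiating $s\mapsto(V_{\theta-s}F)\circ\Phi_s$ gives
$$F\circ\Phi_\theta-V_\theta F=\int_0^\theta\big((X\cdot\nabla-G)V_{\theta-s}F\big)\circ\Phi_s\,ds .$$
Since each $\Phi_s$ preserves the measure,
$$\|F\circ\Phi_\theta-V_\theta F\|\le C\tau\|F\|. \tag{4}$$

**Step 3: proof of (2).** Regard $p$ as an element of $\mathcal W$ and put $P=V_\theta p$. Define
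$$p^i(\cdot)=\mathbb E\big[P(\cdot,t')\mid t'\text{ lies in interval }i\big].$$
These polynomials have degree at most $\deg p$, and they are computable because $\dim\mathcal W=d^{O(D)}$. The operator $V_\theta$ fixes constants, so we may assume $\mathbb Ep=0$. Then $\|P\|=\|p\|\le\|\nabla p\|$.

Let $\omega=\Phi_{-\theta}(x,t)$. There are three errors to bound.

First, (4) gives $\mathbb E|p(x)-P(\omega)|\le C\tau\|p\|$.

Second, the Hermite expansion of $P$ on $\mathbb R^{d+1}$ gives
$$\mathbb E\big(P(\omega)-P(x',t')\big)^2=2\sum_{\ell\le D}\big(1-(1-\sigma^2)^{\ell/2}\big)\|[P]_\ell\|^2\le2D\sigma^2\|p\|^2 .$$

Third, $\mathbb E\big|h_r(t')-\mathbb E[h_r(t')\mid i]\big|\le C\sigma$ for $r\le D$. Indeed, the two unbounded intervals contribute at most $\sqrt{2/M}$ by Cauchy–Schwarz. The other intervals lie in $[-\sqrt{2\log M},\sqrt{2\log M}]$ and contribute at most $1/M$ times the total variation of $h_r$ there. Expanding $P$ in the $h_r$ and using the independence of $x'$ and $t'$, we obtain $\mathbb E|P(x',t')-p^i(x')|\le C\sigma\|p\|$.

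Adding the three bounds proves (2).

**Step 4: proof of (3).** If $F\in\mathcal W$ has components $F_\ell\in\mathcal W_\ell$, then
$$\|\nabla_xF\|^2+j\|\partial_tF\|^2=\sum_\ell\ell\,\|F_\ell\|^2 .$$
The right side is invariant under $V_\theta$. By Jensen's inequality,
$$\frac1M\sum_i\|\nabla p^i\|^2\le\|\nabla_xP\|^2=\|\nabla p\|^2-j\|\partial_tP\|^2 .$$
Since $p$ does not depend on $t$, we have $Gp=t\cdot ap$. Hence
$$\partial_tP=\theta\,ap+\sum_{r\ge2}\frac{\theta^r}{r!}\,\partial_tG^{r-1}(t\cdot ap).$$
The sum has norm at most $C\theta^2\|ap\|$. For a small enough $\theta=\theta(D)$ we get $\|\partial_tP\|\ge\theta\|ap\|/2$, which proves (3).

**Step 5: simulation.** The field $X$ is a polynomial of degree at most $D$, so $\mathbb E\|\nabla^rX\|_F^2\le2D^r$ for every $r$. By Markov's inequality and Step 1, with probability at least $1-\beta/2$ both the length of the trajectory and $\sum_{r\le D}\|\nabla^rX(x,t)\|_F$ are at most $C/\beta$.

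On this event, Taylor's formula bounds $|X|$ and its Lipschitz constant by some $K=\mathrm{poly}(1/\beta)$ on the ball of radius $C/\beta+1$ about $(x,t)$. Euler's method with $\lceil Ke^K/(\beta\sigma)\rceil$ steps then approximates $\Phi_{-\theta}(x,t)$ to within $\beta\sigma$. Two Gaussians with covariance $\sigma^2I$ whose means are this close have total variation distance at most $\beta/2$. This proves (c). $\square$

## B Proof of Theorem 4.1

We use the following anticoncentration inequality.

**Proposition B.1 (Carbery and Wright [4]).** *For nonzero $p\in\mathcal P_D$ and $\rho>0$, we have $\gamma(|p|\le\rho\|p\|)\le C\rho^{1/D}$.*

*Proof of Theorem 4.1.* The case $q=0$ is trivial, so assume $\|q\|=1$. It suffices to prove the three conclusions with $C\sqrt\delta$ in place of $\delta$, and then rescale $\delta$. Set
$$\lambda_D=\delta^2,\qquad\lambda_{j-1}=\lambda_j^{3D+4},\qquad\tau_j=\lambda_{j-1}/\lambda_j=\lambda_j^{3(D+1)},\qquad\sigma=\lambda_0 .$$
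Note that $\sigma\le\tau_j$ for all $j\ge1$. Let $T=\lceil C'\lambda_1^{-2}\log(1/\delta)\rceil$ for a large constant $C'$.

**Construction.** Start from $x_0=x$ and $q_0=q$. Call time $s$ *active* if $\|\nabla q_s\|>\delta$. For $s=0,\dots,T-1$, proceed as follows.

- If $s$ is active, apply Proposition 6.1 to $q_s$ to get a score of some degree $j_s$. Apply its angular step to $x_s$, obtaining $(i_{s+1},x_{s+1})$, and set $q_{s+1}=q_s^{\,i_{s+1}}$.
- Otherwise draw $i_{s+1}$ uniformly from $\{1,\dots,M\}$, and leave $x_s$ and $q_s$ unchanged.

Output $J=(i_1,\dots,i_T)$ and $x'=x_T$, and let $c_J=\mathbb E_\gamma q_T$. The polynomial $q_s$ is determined by $i_1,\dots,i_s$, so all the scores can be computed in advance. There are $M^T=2^{\mathrm{poly}(1/\delta)}$ values of $J$.

We first analyze the construction with exact angular steps. By Theorem 3.3(a) and induction, $(i_1,\dots,i_s)$ is uniform and $x_s\sim\gamma$ is independent of it. This gives (a). It also lets us apply Theorem 3.3 at each time, conditionally on the earlier indices.

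**Progress.** Write $N_s=\|\nabla q_s\|$. At an active time, (3), Proposition 6.1 and Jensen's inequality give
$$\mathbb E[N_{s+1}\mid i_1,\dots,i_s]\le(1-c\lambda_{j_s}^2)\,N_s .$$
Now sum over $s$, using $N_0\le\sqrt D$ and the fact that $N_s>\delta$ at active times. This yields
$$\mathbb E\sum_{s<T\text{ active}}\lambda_{j_s}^2N_s\le C,\qquad\mathbb E\sum_{s<T\text{ active}}\lambda_{j_s}^2\le\frac C\delta. \tag{5}$$
An inactive process stays inactive, so also
$$\mathbb EN_T\le\delta+(1-c\lambda_1^2)^T\sqrt D\le2\delta .$$

**The value of $q$.** We have $\tau_j\le\delta^2\lambda_j^2$. By (2), (5) and the inequality $\|q_T-c_J\|\le N_T$,
$$\mathbb E|q(x)-c_J|\le C\,\mathbb E\sum_{s<T\text{ active}}\tau_{j_s}N_s+\mathbb EN_T\le C\delta .$$
Markov's inequality gives (b).

**Signs of other polynomials.** Given $p$, put $p_0=p$ and update it in the same way as $q_s$. Let $p^J=p_T$, which has degree at most $\deg p$.

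Consider an active time $s$ with $j_s=j$. If $p_s=0$, then $p_{s+1}=0$ and the sign does not change. Otherwise a change of sign forces $|p_s(x_s)|\le|p_s(x_s)-p_{s+1}(x_{s+1})|$. By Proposition B.1, (2) and Markov's inequality, its conditional probability is at most $C\rho^{1/D}+C\tau_j/\rho$ for every $\rho>0$. Taking $\rho=\tau_j^{D/(D+1)}$ bounds it by
$$C\tau_j^{1/(D+1)}=C\lambda_j^3\le C\delta^2\lambda_j^2 .$$
By (5), the probability that the sign ever changes is at most $C\delta$. This gives (c).

Finally, replace each exact step by the simulation of Theorem 3.3(c) with $\beta=\delta/T$. The exact and simulated processes can be coupled, from the same input, to agree with probability at least $1-\delta$. All three conclusions persist, and the cost is as stated. $\square$

## C Proof of Theorem 5.1

In this appendix, constants and $\mathrm{poly}(\cdot)$ may depend on $k,m,\mu$. We begin with a known result. Slot, Tiegel and Wiedmer [25], building on Kane [19], show that matching Gaussian moments fools PTFs. By the duality in [16], this has the following form.

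**Proposition C.1 ([19, 25, 16]).** *For every $m$ and $\alpha\in(0,1)$ there is a degree $D$, independent of $d$ and polynomial in $1/\alpha$ for fixed $m$, with the following property. For every $p\in\mathcal P_m$ there are $q_\pm\in\mathcal P_D$ with $q_-\le\operatorname{sign}p\le q_+$ everywhere and $\mathbb E_\gamma(q_+-q_-)\le\alpha$.*

**Lemma C.2.** *For every $k,m$ and $\alpha\in(0,1)$ there is $D\ge m$, polynomial in $1/\alpha$ for fixed $k,m$, such that each $f\in\mathcal C_{k,m}$ admits $q\in\mathcal P_D$ with*
$$q\ge f\text{ everywhere},\qquad\mathbb E_\gamma q\le\mathbb E_\gamma f+\alpha,\qquad\|q\|\le B:=2\cdot3^D .$$

*Proof.* Replace any $p_i$ that is identically zero by $1$, and let $Z$ be the zero set of $p_1\cdots p_k$. Off this null set, the Fourier expansion of $g$ gives
$$f=\sum_{S\subseteq[k]}\hat g(S)\operatorname{sign}\prod_{i\in S}p_i,\qquad|\hat g(S)|\le1 .$$
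Use Proposition C.1 in degree $2km$ with accuracy $\alpha2^{-k-1}$ to bound each term from above. The sum of these bounds dominates $f$ off $Z$, so by continuity it is nonnegative everywhere. Add an upper bound of the same accuracy for $\mathbf 1_Z=\mathbf 1\{-(p_1\cdots p_k)^2\ge0\}$.

The resulting $q$ has the first two properties. Hypercontractivity gives $\|q\|\le3^D\,\mathbb E_\gamma|q|\le B$. $\square$

### C.1 The algorithm

Put $\alpha=\mu/28$, take $D$ and $B$ from Lemma C.2, and set
$$R=\big\lceil8\alpha^{-2}\log(2/\epsilon)\big\rceil,\qquad\delta=\min\Big\{\frac\alpha{8B},\ \frac\epsilon{8(R+k)^2}\Big\}.$$
Write $\operatorname{clip}$ for projection onto $[0,1]$. The algorithm has sample access to a distribution $\nu$ on $\mathbb R^d\times\{0,1\}$, about which we assume nothing.

**Routing.** Each internal node of the tree stores a polynomial $q$ with $\|q\|\le B$ and its map from Theorem 4.1. An example with current vector $x$ computes $(J,x')$ and moves to child $J$ with current vector $x'$. Its label does not change. The example is *discarded* if $|q(x)-c_J|>\delta B$. It is also discarded, before entering any node, if the squared norm of its current vector exceeds $d/\delta$.

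Give the root weight $w=1$, and divide the weight of each node equally among its children. Let $\nu_y(v)$ be the probability that an example from $\nu$ has label $y$ and enters node $v$. Let $\nu_{v,y}$ be the law of its current vector given this event.

**Growing the tree.** Process each node $v$ as follows.

1. Estimate $\nu_0(v)$ and $\nu_1(v)$ to within $\epsilon w(v)$. If one of the estimates is at most $2\epsilon w(v)$, make $v$ a *light* leaf. Otherwise, if $v$ has depth $2R$, make it a *deep* leaf.
2. If $v$ is not yet a leaf, then for each label $y$ draw samples from $\nu_{v,y}$ and from $\gamma$. Maximize, to within $\alpha$, the concave empirical objective
$$\widehat{\mathbb E}_{\nu_{v,y}}\min(q,1)-\widehat{\mathbb E}_\gamma\max(q,0)\qquad\text{over }q\in\mathcal P_D,\ \|q\|\le B .$$
3. If the value found is at least $3\alpha$ for some $y$, choose one such label and *split $v$ on $y$*, by applying Theorem 4.1 to the polynomial found. Otherwise make $v$ a *settled* leaf.

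The randomized classifier $h$ routes $x$ to a leaf and predicts the label with the larger estimated mass there. It predicts $0$ on discarded inputs.

### C.2 Analysis for an arbitrary distribution

**Proposition C.3.** *The algorithm runs in time $d^{O(D)}2^{\mathrm{poly}(1/\epsilon)}$. With probability at least $0.99$, for every $f\in\mathcal C_{k,m}$ there is an event $\mathcal B_f$, determined by $x$ and the routing seed, such that*
$$\mathbb P_{x\sim\gamma}(\mathcal B_f)\le2\epsilon,\qquad\mathbb P_\nu(h(x)\ne y)\le(1+\mu)\,\mathbb P_\nu\big(\{f(x)\ne y\}\cup\mathcal B_f\big)+6\epsilon .$$

*Proof.* **Sampling.** The tree has $2^{\mathrm{poly}(1/\epsilon)}$ nodes, each of weight at least $2^{-\mathrm{poly}(1/\epsilon)}$. If the estimates in step 1 are accurate, then $\nu_y(v)\ge\epsilon w(v)$ in step 2, so rejection sampling from $\nu_{v,y}$ is affordable.

The class $\{\operatorname{clip}q:q\in\mathcal P_D\}$ has pseudo-dimension $d^{O(D)}$. With $d^{O(D)}2^{\mathrm{poly}(1/\epsilon)}$ draws, the following therefore hold at all nodes with probability at least $0.99$:

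- the estimates in step 1 are accurate;
- every $\operatorname{clip}q$ has empirical mean within $\alpha$ of its true mean, in each sample of step 2;
- every $q\in\mathcal P_D$ with $\|q\|\le B$ satisfies $|\widehat{\mathbb E}_\gamma q-\mathbb E_\gamma q|\le\alpha$;
- all sampled vectors in step 2 have norm at most $d\,2^{\mathrm{poly}(1/\epsilon)}$.

The third item is Chebyshev's inequality for the vector of Hermite features. By the fourth, the subgradient method solves step 2 within the stated time. We assume these events from now on.

Since $\min(q,1)\le\operatorname{clip}q\le\max(q,0)$, a split on $y$ satisfies
$$\mathbb E_{\nu_{v,y}}\operatorname{clip}q-\mathbb E_\gamma\operatorname{clip}q\ge\alpha. \tag{6}$$
At a settled leaf the empirical maximum is at most $4\alpha$. So every nonnegative $q\in\mathcal P_D$ with $\|q\|\le B$ has $\mathbb E_{\nu_{v,y}}\operatorname{clip}q\le\mathbb E_\gamma q+6\alpha$. By Lemma C.2,
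$$\mathbb E_{\nu_{v,y}}f'\le\mathbb E_\gamma f'+7\alpha\qquad\text{for all }f'\in\mathcal C_{k,m}\text{ and both labels }y. \tag{7}$$

**Deep leaves.** Suppose $v$ is split on $y$. Let $P$ be the law of the outcome of routing one draw from $\nu_{v,y}$, on the set $\mathcal J\cup\{\text{discard}\}$. Let $Q$ be uniform on $\mathcal J$. Define $\varphi(J)=\operatorname{clip}c_J$ and $\varphi(\text{discard})=1$. The discarding rule and Theorem 4.1(a,b) give, respectively,
$$\mathbb E_P\varphi\ge\mathbb E_{\nu_{v,y}}\operatorname{clip}q-\delta B,\qquad\mathbb E_Q\varphi\le\mathbb E_\gamma\operatorname{clip}q+\delta B+2\delta .$$
By (6), $\mathrm{TV}(P,Q)\ge\alpha/2$. Since $\sum_J\sqrt{P(J)Q(J)}\le\sqrt{1-\mathrm{TV}(P,Q)^2}$, we obtain
$$\sum_{v'\text{ child of }v}\sqrt{\nu_y(v')w(v')}\le\Big(1-\frac{\alpha^2}8\Big)\sqrt{\nu_y(v)w(v)} .$$
For a split on the other label, Cauchy–Schwarz gives the same inequality with factor $1$.

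Let $n_y(v)$ count the splits on $y$ along the path to $v$. By induction over the tree,
$$\sum_{v\text{ leaf}}\Big(1-\frac{\alpha^2}8\Big)^{-n_y(v)}\sqrt{\nu_y(v)w(v)}\le1\qquad(y=0,1).$$
Every deep leaf has a label $y(v)$ with $n_{y(v)}(v)\ge R$. Hence
$$\sum_{v\text{ deep}}\min\{\nu_{y(v)}(v),\,w(v)\}\le2\Big(1-\frac{\alpha^2}8\Big)^R\le\epsilon. \tag{8}$$
Call a deep leaf *crowded* if $\nu_{y(v)}(v)>w(v)$. By (8), the crowded leaves have total weight at most $\epsilon$. Over the other deep leaves, $\min_y\nu_y(v)$ sums to at most $\epsilon$.

**The event $\mathcal B_f$.** Apply Theorem 4.1(c) recursively to the $k$ polynomials of $f$, keeping the same function $g$. This defines $f_v\in\mathcal C_{k,m}$ at every node. Write $x_v$ for the current vector of an example at $v$. Let $\mathcal B_f$ be the event that the example is discarded, or enters a crowded leaf, or enters a leaf $v$ with $f_v(x_v)\ne f(x)$.

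To bound its probability, take $x\sim\gamma$, continue to route discarded examples, and let examples stay put at leaves. By Theorem 4.1(a), after $\ell$ rounds the law of (node, current vector) is within total variation distance $\ell\delta$ of $w\otimes\gamma$. In the next round, a discard or a change in one of the $k$ signs therefore has probability at most $(\ell+k+3)\delta$.

A discard at the root has probability at most $\delta$. The example ends in a crowded leaf with probability at most $\epsilon+2R\delta$. Altogether,
$$\mathbb P_{x\sim\gamma}(\mathcal B_f)\le\epsilon+8(R+k)^2\delta\le2\epsilon .$$

**Settled leaves.** Let $e_y=\nu_{v,y}(f_v\ne y)$. Applying (7) to $f_v$ with $y=1$, and to $1-f_v$ with $y=0$, gives
$$e_0+e_1\ge1-14\alpha=1-\mu/2 .$$
Since $(1-\mu/2)^{-1}\le1+\mu$,
$$\min_y\nu_y(v)\le(1+\mu)\big(\nu_0(v)e_0+\nu_1(v)e_1\big). \tag{9}$$

**Conclusion.** The error of $h$ at a leaf is at most $\min_y\nu_y(v)+2\epsilon w(v)$, and the leaf weights sum to one. The terms $\min_y\nu_y(v)$ total at most $3\epsilon$ over light leaves, and at most $\epsilon$ over deep leaves that are not crowded.

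By (9), the remaining error is at most $1+\mu$ times the total $\nu$-probability of three events: being discarded, entering a crowded leaf, and entering a settled leaf with $f_v(x_v)\ne y$. These events are disjoint, and each is contained in $\{f(x)\ne y\}\cup\mathcal B_f$. $\square$

### C.3 From the corrupted sample to the population

*Proof of Theorem 5.1.* Run the algorithm with $\nu$ equal to the empirical distribution of the corrupted sample.

Consider all subsets of $\mathbb R^d\times\{0,1\}$ of the form $\{h(x)\ne y\}$ or $\{f(x)\ne y\}\cup\mathcal B_f$, with the routing seed fixed. Treat the contents of the tree, the marks on its leaves, the functions $f$ and $f_v$, and the seed as real parameters. There are at most $S=d^{O(D)}2^{\mathrm{poly}(1/\epsilon)}$ parameters. Membership is decided by at most $S$ arithmetic operations and comparisons, and $S$ does not depend on $n$.

The theorem of Goldberg and Jerrum [15] states that a class of this kind has VC dimension $O(S^2)$. So for $n\ge CS^2/\epsilon^2$, with probability at least $0.99$, the clean sample estimates the $\mathcal D$-probability of all these sets to within $\epsilon$. Whatever the adversary does, each such set $E$ then satisfies
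$$|\nu(E)-\mathcal D(E)|\le\eta+\epsilon. \tag{10}$$

Choose $f$ with $\operatorname{err}(f)\le\mathrm{OPT}+\epsilon$. Averaging (10) over the seed and applying Proposition C.3, we get
$$\mathbb P_\nu(h(x)\ne y)\le(1+\mu)(\mathrm{OPT}+\eta+4\epsilon)+6\epsilon .$$

Now draw $O(1/\epsilon)$ seeds and fix the one with the smallest error on the corrupted sample. By Markov's inequality, each seed has error at most $\epsilon$ above the average with probability at least $\epsilon/2$. The selected seed therefore does so with probability at least $0.99$. One more application of (10) shows that the resulting deterministic classifier satisfies
$$\operatorname{err}(h)\le(1+\mu)\,\mathrm{OPT}+(2+\mu)\,\eta+16\epsilon .$$
Replacing $\epsilon$ by $\epsilon/16$ gives the stated error. The exponent of $d$ is $O(D)$, which by Lemma C.2 is polynomial in $1/\mu$ for fixed $k$ and $m$. $\square$

## D Proof of Proposition 6.1

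Choose $\ell\ge1$ with $\|[q]_\ell\|\ge\|\nabla q\|/D$. Write $[q]_\ell=b\,I_\ell(Q)$ with $\|Q\|_F=1$ and $b\ge c\|\nabla q\|$. Put $s_r=\|Q^{(r)}\|_{\mathrm{op}}$ for $1\le r\le\ell$. Since $s_\ell=1$, there is a smallest $j\le\ell$ with $s_j\ge\lambda_j$.

Let $A$ and $U$ be unit left and right singular vectors of $Q^{(j)}$ for the singular value $s_j$. Then $A=Q^{(j)}U/s_j$ is a symmetric $j$-tensor. Let $z=I_j(A)/\sqrt{j!}$.

For $1\le r<j$ and unit tensors $u,v$ of orders $r$ and $j-r$, the minimality of $j$ gives
$$|\langle A,u\otimes v\rangle|=\frac{|\langle Q,u\otimes v\otimes U\rangle|}{s_j}\le\frac{s_r}{s_j}\le\frac{\lambda_{j-1}}{\lambda_j}.$$
So $z$ has the required regularity. Finally, $A\otimes_jQ$ is symmetric and has Frobenius norm $s_j$. By Proposition A.1,
$$\|aq\|\ge\|[aq]_{\ell-j}\|=b\,\sqrt{j!}\binom\ell j\,\|I_{\ell-j}(A\otimes_jQ)\|\ge b\,s_j\ge c\,\lambda_j\|\nabla q\| .\qquad\square$$
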